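\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\GG}{\mathbb G}
\newcommand{\Cc}{\mathscr C}\newcommand{\Dd}{\mathscr D}\newcommand{\KK}{\mathscr K}
\newcommand{\Tt}{\mathscr T}\newcommand{\Pp}{\mathscr P}\newcommand{\Qq}{\mathscr Q}
\newcommand{\Oo}{\mathcal O}\newcommand{\fG}{\mathfrak G}\newcommand{\one}{\mathbf 1}
\newcommand{\SH}{\mathrm{SH}}\newcommand{\SHA}{\mathrm{SH}^{\mathbb A^1}\!}
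\newcommand{\MGL}{\mathrm{MGL}}\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\ev}{\mathrm{ev}}\newcommand{\sto}{\rightsquigarrow}
\DeclareMathOperator{\Spc}{Spc}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\RE}{Re}

\begin{document}
\title{The primes of cellular motivic homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14F42. Secondary: 18G80, 55P42, 55S10}

\begin{abstract}
Heller and Ormsby proved that the tensor triangular spectrum of compact cellular
motivic spectra surjects onto the homogeneous spectrum of Milnor--Witt $K$-theory.
We compute this tensor triangular spectrum, with its topology, over every field.
It depends only on the characteristic of the field and on its space of orderings.
In particular we find all the fibers of the comparison map.
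\end{abstract}
\maketitle

\section{Introduction}

By the thick subcategory theorem of Hopkins--Smith \cite{HS}, Morava $K$-theories account
for all tensor triangular primes of finite spectra. The motivic counterpart of finite
spectra is the category $\Cc(F)$ of compact cellular spectra over a field $F$, the thick
subcategory of $\SHA(F)$ generated by the spheres $S^{a,b}$. Heller and Ormsby
\cite[Theorem 1.1]{HO} bounded its spectrum from below. They showed, for $\chr F\neq2$,
that Balmer's comparison map
\[
\rho^\bullet:\Spc(\Cc(F))\longrightarrow\Spec^h(K^{MW}_*(F))
\]
is surjective. Computing the source is listed as an open problem in the recent survey
\cite{Mor}. We solve it for every field.

One space in the answer needs to be introduced. For an $\FF_p$-algebra $K$, let
$K\{\!\{\phi\}\!\}$ be the ring of power series with $\phi c=c^p\phi$. Its units form the
automorphism group $G(K)$ of the additive formal group. Consider the series
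\begin{equation}\label{eq:x}
x(t)=\sum_{0\le u<i}c_{iu}\,t^{1/p^{u+1}}\phi^i
\quad\text{with coefficients in }K[t^{1/p^\infty}]/(t).
\end{equation}
Let $V_p\subseteq\Spec\FF_p[c_{iu}]$ be the reduced closed subscheme defined by
\[
x(s)x(t)=x(t)x(s)\quad(p\text{ odd}),\qquad x(s)x(t)=0\quad(p=2).
\]
Let $G$ act by conjugation and give $c_{iu}$ degree $p^{-u}$. Define $S_p$ to be the
Zariski space of $G$-invariant homogeneous prime ideals of $\Oo(V_p)$. Write
$a_{p,\infty}\in S_p$ for the origin. For $n\ge1$, write $w_{p,n}\in S_p$ for the ideal
generated by all the coordinates except the $c_{i0}$ with $i\ge n$.

\begin{theorem}\label{thm:main}
Let $F$ be any field and $X_F$ its space of orderings. The points of $\Spc(\Cc(F))$ are
the following, without repetition:
\begin{enumerate}[(1)]
\item one point $a_0$;
\item for each prime $p$, the points of $S_p$, and points $a_{p,n}$, $q_{p,n}$ for
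$1\le n<\infty$;
\item for each prime $p\ne\chr F$, points $e_{p,n}$ for $1\le n\le\infty$;
\item the points of $X_F\times\Spc(\SH^{\mathrm{fin}})$.
\end{enumerate}
Let $r_{\alpha,n}$ be the point of type (4) given by $\alpha\in X_F$ and the $2$-primary
$K(n)$, $0\le n\le\infty$. The specialization order is generated by the orders on the
spaces $S_p$ and $X_F\times\Spc(\SH^{\mathrm{fin}})$ and by the following relations,
wherever both sides are defined:
\begin{gather*}
a_0\sto a_{p,n}\sto a_{p,m},\qquad a_0\sto e_{p,n}\sto e_{p,m},\qquad
q_{p,n}\sto q_{p,m}\qquad(n\le m),\\
e_{p,n}\sto a_{p,n},\qquad q_{p,n}\sto a_{p,(p-1)n},\qquad q_{p,n}\sto w_{p,n},\qquad
r_{\alpha,n}\sto e_{2,n+1},\qquad r_{\alpha,n}\sto q_{2,n+1}.
\end{gather*}
A subset is closed if and only if it is stable under specialization, meets each $S_p$ and
$X_F\times\Spc(\SH^{\mathrm{fin}})$ in a closed subset, and either contains $a_0$ or
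contains points of types (2) and (3) for only finitely many $p$.
\end{theorem}

By \cite[Theorem 4.10]{Bal05}, this classifies the thick subcategories of $\Cc(F)$ that
are stable under Tate twists. Types (3) and (4) come from \'etale and real realization.
Type (2) comes from formal groups in characteristic $p$: the point $a_{p,n}$ from a formal
group of height $n$, the point $q_{p,n}$ from an automorphism of order $p$ at height
$(p-1)n$, and $S_p$ from infinitesimal symmetries of the additive formal group.

In the notation of \cite{Tho,HO} for the primes of $K^{MW}_*(F)$, the fibers of
$\rho^\bullet$ not associated with orderings are as follows.

\begin{corollary}\label{cor:fibers}
Let $\chr F\neq2$. The fiber of $\rho^\bullet$ over $([F^\times],\eta)$ is $\{a_0\}$. The
fiber over $([F^\times],2)$ is $\{q_{2,1},w_{2,1}\}$. The fiber over $([F^\times],\eta,p)$
consists of the remaining points of types (2) and (3) at $p$, and has cardinality
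$2^{\aleph_0}$.
\end{corollary}

\begin{remark}
The map $\Spc(\SHA(F)^c)\to\Spc(\Cc(F))$ is surjective by \cite[Theorem 1.3]{Bal18}. So
Theorem~\ref{thm:main} also strengthens the Heller--Ormsby lower bound for all compact
motivic spectra. We do not compute $\Spc(\SHA(F)^c)$ itself.
\end{remark}

Realization functors were used to produce primes in \cite{HO,Joa}, and the subspace (4) is
identified in \cite[\S5]{HO} using Bachmann's theorem \cite{Bac18}. Over $\mathbb C$,
Gheorghe \cite{Ghe} and Krause \cite{Kra} constructed exotic periodicities. Du and Vishik
\cite{DV} found many primes of the noncellular category. For Tate motives, there are
computations by Peter \cite{Pet} (rationally, for $F$ algebraic over $\Q$), Gallauer
\cite{Gal}, and Schemeil--Sparks \cite{SS} (with $\FF_p$-coefficients, for
$p\neq\chr F$).

At infinite height we use Palmieri's nilpotence theorem \cite{Pal99,Pal01}, whose odd
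primary case is in the preprint \cite{Pal26}. Litterell \cite{Lit} resolved Palmieri's
thick subcategory conjecture for the mod $2$ Steenrod algebra, and we claim no novelty for
Proposition~\ref{prop:inv} at $p=2$. When $p=\chr F$, and only then, we use the preprint
\cite{BH26} of Bachmann--Hopkins.

\subsection*{Outline}
Section~\ref{sec:prelim} collects tools. Section~\ref{sec:fg} finds the primes of the
moduli stack of formal groups, and Section~\ref{sec:tors} compares them with motivic
primes. Section~\ref{sec:rat} shows that rational Tate motives have a single prime over
any field. Section~\ref{sec:spec} determines the specializations and proves the results
above. Section~\ref{sec:q} lists what remains open.

\subsection*{Notation}
\begin{itemize}
\item $\one$ and $\otimes$: the unit and product, also for motivic spectra.
\item $\Pp\sto\Qq$: the prime $\Qq$ is in the closure of $\Pp$, that is,
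$\Qq\subseteq\Pp$.
\item $U(X)$: the complement of $\supp(X)$.
\item $D^b(H)$: the bounded derived category of finite-dimensional representations of $H$.
\item $K(0)=H\Q$ and $K(\infty)=H\FF_p$.
\end{itemize}
We usually fix $p$ and drop it from the names of points.

\section{Preliminaries}\label{sec:prelim}

\subsection{Primes and rings}
Let $\KK$ be a small, rigid, idempotent complete, stable symmetric monoidal
$\infty$-category. The sets $\supp(X)$ and $U(X)$ generate the constructible topology on
$\Spc(\KK)$, which is compact Hausdorff. A subset is closed exactly when it is
constructibly closed and stable under specialization. The functor $\Spc$ takes filtered
colimits to limits.

A \emph{ring} is an associative algebra in $\Ind\KK$. Since $\one$ is compact, a filtered
colimit of nonzero rings is nonzero. For a prime $\Pp$, let $R_\Pp$ be the finite
localization away from $\Pp$ of the ring $\bigotimes_{X\notin\Pp}X^\vee\otimes X$.

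\begin{lemma}\label{lem:ring}
\begin{enumerate}[(a)]
\item For a tensor functor $f$, the prime $\Pp$ is in the image of $\Spc(f)$ if and only
if $f(R_\Pp)\ne0$.
\item If $N$ is a nonzero $R_\Pp$-module, then $\{X\in\KK\mid X\otimes N=0\}=\Pp$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $f(R_\Pp)\neq0$ exactly when no $f(X)$ with $X\notin\Pp$ lies in the thick ideal
generated by $f(\Pp)$. So (a) follows from \cite[Lemma 2.2]{Bal05}. In (b), $N$ is killed
by $\Pp$ and is a retract of $X^\vee\otimes X\otimes N$ for $X\notin\Pp$.
\end{proof}

\subsection{Smith's idempotents}
Suppose $\KK$ is $p$-local. We use a form of J.~Smith's construction
\cite[Appendix C]{Rav}. The partition $\lambda=((p-1)d,\dots,2(p-1),p-1)$ of
$N=(p-1)\binom{d+1}2$ has no hook length divisible by $p$. Its central idempotent
therefore lies in $\Z_{(p)}[\Sigma_N]$. Let $\sigma_dX$ be the corresponding summand of
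$X^{\otimes N}$. The operation $\sigma_d$ commutes with tensor functors and preserves
retracts.

\begin{lemma}\label{lem:smith}
\begin{enumerate}[(a)]
\item If $X$ is a sum of $a$ even and $b$ odd suspensions of $\one$, then $\sigma_dX$ is a
sum of suspensions of $\one$. The sum is nonempty exactly when $d\le a+b/(p-1)$.
\item If $X$ has a finite filtration whose maps become split monic after tensoring with an
object $R$, then $R\otimes\sigma_dX\simeq R\otimes\sigma_d(\operatorname{gr}X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a) the idempotent is a matrix over $\Z_{(p)}$, so we may compute its rank over $\Q$.
By the hook theorem \cite{BR}, the rank is nonzero exactly when $\lambda_{a+1}\le b$.

In (b), $R\otimes X\simeq R\otimes\operatorname{gr}X$ as filtered objects. Applying this
to one factor at a time shows that the filtration of $R\otimes X^{\otimes N}$ has split
monic maps. So does that of its retract $R\otimes\sigma_dX$, whose associated graded is
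$R\otimes\sigma_d(\operatorname{gr}X)$.
\end{proof}

The next lemma is a $p$-local relative of Hyslop's nilpotence theorem \cite{Hys}.

\begin{lemma}\label{lem:steel}
Let $\Pp$ be a prime such that every $X\in\KK$ has $\sigma_dX\in\Pp$ for some $d$. If two
rings $R$, $R'$ both have $\Pp$ as their class of compact acyclics, then
$R\otimes R'\neq0$.
\end{lemma}
\begin{proof}
Otherwise the unit of $R$ factors through a map $f:\one\to X$ in $\KK$ with
$R'\otimes f=0$. Note that $R\otimes f$ is split monic. Let $C$ be the cone of $f$.
Lemma~\ref{lem:smith}(b), applied with $R$ and then with $R'$, gives
\[
\sigma_d(X\oplus\one^j)\in\Pp\ \Longrightarrow\ \sigma_d(C\oplus\one^{j+1})\in\Pp
\ \Longrightarrow\ \sigma_d(X\oplus\Sigma\one\oplus\one^{j+1})\in\Pp.
\]
The last object has $\sigma_d(X\oplus\one^{j+1})$ as a retract. Starting from
$\sigma_dX\in\Pp$, we reach $\sigma_d(\one^d)\in\Pp$. This contradicts
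Lemma~\ref{lem:smith}(a).
\end{proof}

\subsection{The Chow $t$-structure}\label{sec:chow}
Let $\Tt$ be the category of all $p$-local cellular spectra over $F$. Then $\Spc(\Tt^c)$
is the part of $\Spc(\Cc(F))$ over $\Spec\Z_{(p)}$. We recall a construction of
Bachmann--Kong--Wang--Xu \cite{BKWX}, with the argument, since we do not invert the
characteristic.

Call a spectrum \emph{pure} if it is a finite iterated extension of spheres $S^{2w,w}$.
These spheres generate the connective part of a multiplicative $t$-structure on $\Tt$.
Truncation and boundedness will refer to this $t$-structure. Let
$\Gamma_wX=\operatorname{map}(S^{2w,w},X)$. Then $X\in\Tt_{\le0}$ exactly when $\Gamma_*X$
is coconnective. It follows that $X=\operatorname{colim}\tau_{\ge-n}X$ for all $X$.

Let $L=\Z_{(p)}[x_1,x_2,\dots]$ be the Lazard ring. There is an equivalence
$\MGL/(x_1,x_2,\dots)\simeq H\Z$, by \cite{Hoy} for $p\ne\chr F$ and by \cite{BH26} in
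general. It gives a tower $f_q\MGL$ with layers $\Sigma^{2q,q}H\Z\otimes L_q$, where
$f_q\MGL$ is built from spheres $S^{2w+i,w}$ with $w\ge q$ and $i\ge0$ \cite{Spi}. Hence
$\Gamma_*\MGL$ is connective with $\pi_0=L$.

Both $\MGL$ and $\MGL/\one$ are filtered colimits of pure spectra, and duals of pure
spectra are pure. So tensoring with either is $t$-exact. Consequently
$\Gamma_*(\MGL\otimes-)$ is $t$-exact, and every bounded above object is the totalization
of its $\MGL$-Adams resolution.

Put $A=\tau_{\le0}\one$. Then $\Gamma_*(A\otimes\MGL^{\otimes\bullet+1})$ is the discrete
cosimplicial graded ring presenting the stack $\mathcal M$ of $p$-local formal groups.
Base change to this resolution is therefore a fully faithful tensor functor from compact
$A$-modules to $\operatorname{Perf}(\mathcal M)$. Its image $\Dd$ is the thick subcategory
generated by the twists of $\Oo$. It contains all vector bundles, as one sees by filtering
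comodules by degree. We obtain a tensor functor
\[
\Phi=A\otimes-:\Tt^c\longrightarrow\Dd
\]
which commutes with extension of $F$. It sends a pure $X$ to the vector bundle
$\MGL_{2*,*}X$.

For a formal group $\fG$ over a field $K$ and $X\in\Dd$, let $X_\fG$ be the fiber of $X$
at $\fG$. For $X\in\Tt^c$ we mean the fiber of $\Phi X$. For example, $(\PP^m_+)_\fG$ is
dual to $K[z]/z^{m+1}$, where $z$ is a coordinate on $\fG$.

\section{Primes from formal groups}\label{sec:fg}

Let $\fG$ be a formal group over an algebraically closed field $K$ of characteristic $p$.
If $\fG$ has height $n\le\infty$, put $a_n=\{X\in\Dd\mid X_\fG=0\}$. By the graded
Nakayama lemma, $a_\infty=0$.

Now let $H\subseteq\operatorname{Aut}\fG$ be either $C_p$ or
$\GG_{a(r)}=\Spec K[t^{1/p^r}]/(t)$ with $r\geq1$. In the first case let $\partial$ be
$\zeta-1$, for a generator $\zeta$. In the second let $\partial$ be the element of the
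group algebra dual to $t^{1/p}$. Put
\[
\Pp(\fG,H)=\{X\in\Dd\mid X_\fG\text{ is perfect over }K[\partial]/\partial^p\}.
\]
This is the preimage of a prime of $D^b(H)$ \cite{SFB,FP}. That prime contains every
projective module over a nontrivial quotient of $H$.

At finite height $n$, the group $\operatorname{Aut}\fG$ consists of the units of the
maximal order in a division algebra. Its nontrivial elementary abelian $p$-subgroups have
order $p$, and exist exactly when $n=(p-1)h$. They are all conjugate, by Skolem--Noether
and because their centralizers in the division algebra contain a uniformizer. We put
$q_h=\Pp(\fG,C_p)$. Since $\zeta-1$ is an endomorphism of height $h$,
\begin{equation}\label{eq:zeta}
\zeta(z)=z+cz^{p^h}+\cdots\quad\text{with }c\neq0.
\end{equation}

\subsection{Infinite height}
Representations of $G$ are graded comodules over the polynomial part of the dual Steenrod
algebra. Let $D\subset G$ be the normal subgroup of series $1+\sum_{i\ge1}\xi_i\phi^i$
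with $\xi_i^{p^i}=0$. Palmieri's nilpotence theorem, applied to the unit of a ring, says
the following.

\begin{theorem}[{\cite{Pal99,Pal01}, \cite[Theorem 1]{Pal26}}]\label{thm:pal}
A nonzero ring in $\Ind D^b(G)$ has nonzero restriction to $D$.
\end{theorem}

\begin{prop}\label{prop:inv}
Restriction identifies the space of $G$-invariant homogeneous primes of
$H^{\ev}(D;\FF_p)$ with $\Spc(D^b(G))$.
\end{prop}
\begin{proof}
Let $G_n$ be the quotient of $G$ that forgets $\phi^i$ for $i>n$. Let $D_n$ be the image
of $D$, a finite normal subgroup. We have $\Spc(D^b(D_n))=\Spec^hH^{\ev}(D_n)$, and the
support of an object is the zero set of its annihilator \cite{FP,BIKP}. Passing to the
limit, Theorem~\ref{thm:pal} and Lemma~\ref{lem:ring} give a surjection
\[
\pi:\Spec^hH^{\ev}(D)\longrightarrow\Spc(D^b(G)).
\]
The preimage of a support is the zero set of an invariant ideal.

Conversely, let $I\subset H^{\ev}(D_n)$ be a proper invariant homogeneous ideal. We
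construct an object of $D^b(G_n)$ with $D_n$-support $V(I)$. If $I$ is nilpotent, take
$\one$. Otherwise choose $\kappa\in D^b(D_n)$ with support $V(I)$, and replace $I$ by a
power that annihilates $\kappa$. Choose an even $j>0$ with $V(I_j)=V(I)$.

Let $Q\ne0$ be a $G_n$-module that is projective over $D_n$, such as the $n$th Steinberg
module of a general linear group containing $G_n$. Put
$\Omega=\ker(Q^\vee\otimes Q\to\one)^{\otimes j}$. The connecting map
$\Sigma^{-j}\one\to\Omega$ is an isomorphism in the stable category of $D_n$. It induces a
$G_n$-equivariant surjection $\Hom_{D_n}(\Omega,\one)\to H^j(D_n)$. Let $W$ be the
preimage of $I_j$, let $d=\dim W$, and let $C\in D^b(G_n)$ be the cone of the evaluation
map $\Omega\to W^\vee$.

In the stable category of $D_n$, the object $C$ is the cone of a map
$\Sigma^{-j}\one\to\one^d$ whose components span $I_j$. At a prime outside $V(I)$ one
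component is invertible, so $C\simeq\one^{d-1}$ and $\sigma_dC=0$ there. On the other hand
$\one^d\to C$ splits after tensoring with $\kappa$. By Lemma~\ref{lem:smith}, $\kappa$ is
then a retract of $\kappa\otimes\sigma_dC$. Thus $Q\oplus\sigma_dC$ has support $V(I)$.

So the preimages under $\pi$ of closed sets are exactly the zero sets of invariant
homogeneous ideals. The largest invariant ideal in a homogeneous prime $\mathfrak p$ is
the kernel of the coaction $H^{\ev}(D)\to H^{\ev}(D)/\mathfrak p\otimes\Oo(G)$. It is
prime, because $G$ is geometrically integral, and it has the same image under $\pi$ as
$\mathfrak p$. The proposition follows.
\end{proof}

To make this explicit we need a bound on commuting series. Put
$\Lambda=K[t^{1/p^\infty}]/(t)$.

\begin{lemma}\label{lem:comm}
Let $x=\sum_{i\ge m}x_i\phi^i$, where $m\ge1$, the $x_i\in\Lambda$ are nilpotent, and
$x_m\neq0$. If $x(s)$ and $x(t)$ commute, then $x_i^{p^{\min(i,2m)}}=0$ for all $i$. In
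particular $x(t_1)x(t_2)x(t_3)=0$.
\end{lemma}
\begin{proof}
Let $f(a)\le\infty$ be the least $i$ with $x_i^{p^a}\neq0$. This is nondecreasing, and we
set $f(\infty)=\infty$. Let $\Lambda_a$ be the quotient of $\Lambda$ by the kernel of the
$p^a$th power map. Comparing the orders in $\phi$ of $x(s)x(t)$ and $x(t)x(s)$ over
$\Lambda_a\otimes\Lambda_b$ gives
\begin{equation}\label{eq:f}
f(a)+f(b+f(a))=f(b)+f(a+f(b)).
\end{equation}
Taking $a=0$ shows that $f(b)=m$ implies $f(b+m)=f(m)$. Since $x_m$ is nilpotent, this
forces $f(m)>m$. If $f(m)=\infty$ we are done, so assume it is finite.

Let $a\le m$ be least with $m':=f(a)>m$. Then $f$ is finite on $[0,m+a)$. Applying
\eqref{eq:f} to the pairs $(a-1,a)$ and $(0,a)$ gives
\[
m'+f(a-1+m')=m+f(a+m)=m'+f(m').
\]
As $a-1+m'\ge a+m$, the first equality forces $f(a+m)=\infty$. The second then gives
$f(m')=\infty$, so $m'\ge m+a$. Thus $x_i^{p^a}=0$ for $i<m+a$, and $x_i^{p^{m+a}}=0$ for
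all $i$.
\end{proof}

\begin{prop}\label{prop:S}
We have $\Spc(D^b(G))\cong S_p$. Every point except the origin is given by a subgroup
$\GG_{a(r)}\subset G_K$ for some $K$. Those with $r=1$ are the $w_h$, given by
$z\mapsto z+t^{1/p}z^{p^h}$.
\end{prop}
\begin{proof}
By Suslin--Friedlander--Bendel \cite{SFB}, the scheme of homomorphisms
$\GG_{a(n)}\to D_n$ maps to $\Spec H^{\ev}(D_n)$ by a natural universal homeomorphism. A
homomorphism goes to the point defined by its operator $\partial$. In the limit,
$\Spec H^{\ev}(D)$ is universally homeomorphic to the scheme of $\xi(t)\in D(\Lambda)$
with $\xi(s+t)=\xi(s)\xi(t)$. Here $G$ acts by conjugation, and the grading corresponds to
rescaling $t$.

Let $p$ be odd. By Lemma~\ref{lem:comm}, the formulas $x=(\xi-1)-(\xi-1)^2/2$ and
$\xi=1+x+x^2/2$ are inverse bijections between such homomorphisms and additive series $x$,
without constant term in $\phi$, for which $x(s)$ and $x(t)$ commute. The lemma also shows
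that $\xi$ automatically lies in $D$, and that $x$ has the form \eqref{eq:x}.

Let $p=2$ and put $x=\xi-1$, so that $x(s+t)-x(s)-x(t)=x(s)x(t)$. The leading coefficient
$x_m$ is additive. If $x(s)x(t)\neq0$, its leading coefficient has the form
$x_m(s)x_j(t)^{2^m}$. By symmetry this is a nonzero multiple of $x_m(s)x_m(t)$, and it is
a coboundary. That is impossible, since $H^*(\GG_{a(n)})$ is a polynomial ring on $H^1$.
So $x(s)x(t)=0$ and $x$ is additive. The converse is clear.

In both cases the reduced scheme is $V_p$, and Proposition~\ref{prop:inv} applies. By
Lemma~\ref{lem:comm}, a nonzero $K$-point involves only finitely many values of $u$. If
$r-1$ is the largest, then $\xi$ embeds $\GG_{a(r)}$. If $r=1$, then $x=t^{1/p}\phi^hg$
with $g\in G(K)$, which is conjugate to a multiple of $t^{1/p}\phi^h$.
\end{proof}

\subsection{All heights}
Let $\Oo_n\in\Dd$ be the commutative algebra $L/(p,v_1,\dots,v_{n-1})$, and let
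$\Oo_\infty=\operatorname{colim}\Oo_n$. The \emph{height} of a prime is the supremum of
the $n$ for which it lies in $\supp(\Oo_n)$.

\begin{prop}\label{prop:D}
The points of $\supp(\Oo_1)\subset\Spc(\Dd)$ of finite height are the $a_n$ and $q_h$.
Those of infinite height form a closed subspace homeomorphic to $S_p$.
\end{prop}
\begin{proof}
Let $\Pp$ have finite height $n$, so that $R_\Pp\otimes_Av_n^{-1}\Oo_n\neq0$. Let
$\fG/\overline\FF_p$ have height $n$. By Morava's change of rings theorem, $R_\Pp$ has
nonzero image in $\Ind D^b(\operatorname{Aut}\fG)$. For a profinite group, restrictions to
finite elementary abelian $p$-subgroups jointly detect tensor nilpotence \cite{BG}. Here
there are at most two up to conjugacy. By \cite[Theorem 1.3]{Bal18}, $\Pp$ comes from one
of them, so it is $a_n$ or $q_{n/(p-1)}$.

By Lazard's theorem the infinite height locus is $BG$, so compact $\Oo_\infty$-modules
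form $D^b(G)$. By Lemma~\ref{lem:ring}, $S_p$ maps onto the primes of infinite height. To
see that the map is an embedding, take $M\in D^b(G)$. It descends to a compact
$\Oo_n$-module $M_n$ with $n<\infty$. For an $\Oo_\infty$-module $N$, we have
$N\otimes_AM_n=0$ if and only if $N\otimes_{\Oo_n}M_n=0$. One direction follows from the
bar construction, and the other from the finite Postnikov tower of
$\Oo_n\otimes_A\Oo_n$. So $M_n$, viewed in $\Dd$, pulls back to an object with the same
support as $M$.
\end{proof}

The following complexes will separate many of these points.

\begin{lemma}\label{lem:test}
Let $X$ be pure, let $(\fG,H)$ be as above, and let $\overline H$ be the image of $H$ in
$GL(X_\fG)$. Put $X'=(\one\oplus X^{\oplus j})^{\otimes j}$ and $X^\sharp=\sigma_dX'$,
where $d$ is the number of cells of $X'$. Then $\Phi X^\sharp$ is a nonzero vector bundle.
For large $j$, the module $X^\sharp_\fG$ is projective over $\overline H$. In particular
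$\Phi X^\sharp\in\Pp(\fG,H)$ if $\overline H\neq1$.
\end{lemma}
\begin{proof}
The first claim is Lemma~\ref{lem:smith}(a). Matrix coefficients generate
$\Oo(\overline H)$, so for large $j$ this projective module is a quotient, hence a
summand, of $X'_\fG$. Thus $X'_\fG$ is stably isomorphic to a module of dimension less
than $d$, which $\sigma_d$ kills.
\end{proof}

\section{The torsion fibers}\label{sec:tors}

Put $T=\one/(p,[-1])$ and $Z_p=\supp(T)$. If $p\neq\chr F$, Bachmann's rigidity theorem
\cite{Bac21} identifies $p$-complete \'etale motivic spectra with $p$-complete
hypersheaves of spectra on the small \'etale site of $F$. Let $\RE$ be the resulting
functor from $\Tt$ to $p$-complete spectra, given by the stalk at $\overline F$. It sends
$\MGL$ to $MU^\wedge_p$, and it agrees with completed Betti realization on the varieties
over $\Z$ used below. Define
\[
e_n=\{X\in\Tt^c\mid K(n)\otimes\RE X=0\}\in Z_p,\qquad1\le n\le\infty.
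\]
Finite spectra of type $n$ show that these are distinct.

\begin{theorem}\label{thm:tors}
The map $\varphi=\Spc(\Phi)$ restricts to a closed embedding $\supp(\Oo_1)\to Z_p$. The
complement consists of the $e_n$ if $p\neq\chr F$, and is empty otherwise.
\end{theorem}

The category $\Tt^c$ is the filtered colimit of the corresponding categories for finitely
generated subfields. The map $\varphi$ and the points $e_n$ are compatible with this
colimit. So for the rest of this section we assume that $F$ is finitely generated.

\subsection{A bounded object}
Let $\one_\et\in\Tt$ be the image of the unit under the right adjoint to $p$-complete
\'etale localization. If $p=\chr F$, set $\one_\et=0$ and $\RE=0$. Let $W$ be the fiber of
$T\to T\otimes\one_\et$. The following is a Quillen--Lichtenbaum statement of the kind
studied in \cite{BEO,BBX}.

\begin{lemma}\label{lem:W}
The object $W$ is bounded above. If $X\in\Tt$ and $\RE(X\otimes T)=0$, then
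$X\otimes T\simeq X\otimes W$.
\end{lemma}
\begin{proof}
Let $p=\chr F$. By \cite{BH26}, $\pi_{**}(\one^\wedge_p)$ is the tensor product over
$\Z[\eta]$ of the Adams--Novikov $E_2$-page with $K_*^{MW}(F)^\wedge_p$. The first factor
lies in Chow degrees $\le0$, where $\pi_{a,w}$ has Chow degree $a-2w$. The group
$K^{MW}_n(F)^\wedge_p$ has Chow degree $n$ and vanishes above the transcendence degree of
$F$. So $W=T$ is bounded above.

Now let $p\neq\chr F$ and put $c=\operatorname{cd}_pF(\sqrt{-1})<\infty$. For any
$X\in\Tt$, the groups $H^s(F,\pi_t\RE(X\otimes T))$ vanish for $s>c$. This is clear for
odd $p$. For $p=2$ the coefficients are $\pi_t\RE(X/2)\otimes M$, where $M$ is a lattice
and $M/2$ is the permutation module on $\pm\sqrt{-1}$, so Shapiro's lemma applies. Hence
the \'etale sections of $X\otimes T$ commute with colimits in $X$, and the descent
spectral sequence computes $\pi_{**}(X\otimes T\otimes\one_\et)$. This gives the second
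claim.

By the Beilinson--Lichtenbaum theorem, the cofiber of the map from motivic to \'etale
cohomology of $F$ consists of the groups $H^s(F,\mu_p^{\otimes q})$ with $s>q$. These have
Chow degree $2q-s<s$. Multiplication by $[-1]$ is bijective on them for $s>c$. So
$H\FF_p\otimes W$ is bounded above, and therefore so is $H\Z\otimes W$. Each
$\pi_{a,w}(f_q\MGL\otimes W)$ vanishes for large $q$, by Morel's connectivity theorem and
the descent spectral sequence. It follows that $\MGL\otimes W$ is bounded above. Thus
$\tau_{>n}W$ is $\MGL$-acyclic for large $n$, and it suffices to show that $W$ is
$\MGL$-local.

The object $T\otimes\one_\et$ is local, since the \'etale sheaf of $T$ is the limit of a
Postnikov tower whose layers are $H\Z$-modules. The $\eta$-completion of $T$ is its
$\MGL$-localization \cite{Man}. Finally, $T\to T^\wedge_\eta$ is an isomorphism on
$\pi_{**}$. For odd $p$ this holds because $\eta$ acts by zero. For $p=2$ it holds because
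$c<\infty$; see \cite{HKO} and \cite[\S5]{BH20}.
\end{proof}

\begin{lemma}\label{lem:Y}
There is a bounded $Y\in\Tt^c$ with $\supp(Y)\subseteq Z_p$, $\RE Y=0$ and
$\supp(\Phi Y)=\supp(\Oo_1)$.
\end{lemma}
\begin{proof}
Note that $\Phi[-1]=0$ for degree reasons. If $p=\chr F$, take $Y=T$.

Otherwise let $p_\epsilon$ be the endomorphism of $\one$ given by the $p$th power map of
$\GG_m$. A primitive $p$th root of unity $\zeta$ lies in the fiber of that map. It defines
$S^{0,-1}\to\one/p_\epsilon$ over $F(\zeta)$, with class $\zeta$ in motivic cohomology.
Taking the $(p-1)$st tensor power and transferring to $F$ gives a map
\[
g:S^{0,1-p}\longrightarrow M=(\one/p_\epsilon)^{\otimes(p-1)}
\]
with nonzero class in $\mu_p^{\otimes(p-1)}$. So $\RE g$ is injective on mod $p$ homology.
But $\Phi g=0$, since its source is in degree $2p-2$ and its target is in degrees at most
$p-2$.

Let $C$ be the cone of $g$ and put $m=2^{p-2}$. The mod $p$ homology of $\RE C$ has even
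dimension $m-1$ and odd dimension $m$. In contrast, $\Oo_1\otimes_A\Phi C$ has a summand
consisting of $m$ even and $m$ odd suspensions of $\Oo_1$. Take
$d=m+\lfloor m/(p-1)\rfloor$ and $Y=\sigma_dC\otimes T$. Lemma~\ref{lem:smith}(a) gives
the claims about $\RE Y$ and $\Phi Y$. By Lemma~\ref{lem:W}, $Y\simeq\sigma_dC\otimes W$
is bounded above. It is bounded below because it is compact.
\end{proof}

\subsection{Frobenius}
We view $\Ind\Dd$ as the category of $A$-modules in $\Tt$. Unadorned tensor products are
formed in $\Tt$.

\begin{lemma}\label{lem:frob}
Let $B_1$, $B_2$ be commutative $\Oo_n$-algebras, $1\le n\le\infty$. The map
\[
\pi_{0,0}(B_1\otimes B_2)\longrightarrow\pi_{0,0}(B_1\otimes_{\Oo_n}B_2)
\]
becomes an isomorphism in the colimit along the $p$th power maps.
\end{lemma}
\begin{proof}
An $E_\infty$-$\FF_p$-algebra $P$ has a natural endomorphism $\psi$ of its underlying
spectrum which is the $p$th power on $\pi_0$. It is the Tate-valued Frobenius
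$P\to P^{tC_p}$ of \cite[\S IV.1]{NS}, followed by the projection of
$P^{tC_p}\simeq\prod_{i\in\Z}\Sigma^iP$ onto the factor $i=0$. It is also defined for
nonunital algebras, and it is null when the multiplication is trivial. In particular it is
null on the fiber of a square-zero extension.

For a commutative $\Oo_1$-algebra $B$, the spectrum $\Gamma_0B$ is an algebra over
$\tau_{\ge0}\Gamma_0\Oo_1=\FF_p$. Put $\Psi(B)=(\Gamma_0B)[\psi^{-1}]$. The functor $\Psi$
commutes with sifted colimits and inverts square-zero extensions.

We claim that $\Psi(B)\simeq\Psi(B\otimes A)$. First, the tower
$\{Y\otimes\tau_{>k}\one\}_k$ is pro-zero, because its terms are bounded above and their
connectivity tends to infinity. Objects with this property form a thick ideal of $\Tt$. It
contains $\Oo_1$ by Lemma~\ref{lem:Y}, and hence it contains $B$. Now let
$J_k=\Gamma_0(B\otimes\tau_{>k}\one)$. The maps $\tau_{\le k}\one\to\tau_{\le k-1}\one$
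are square-zero extensions \cite[Corollary 7.4.1.28]{Lur}, so $\psi$ is null on the
cofiber of $J_k\to J_{k-1}$. Thus $\psi^k(\pi_*J_0)$ lies in the image of $\pi_*J_k$,
which is zero for large $k$. This proves the claim.

The claim shows that $\Psi$ inverts
$B_1\otimes B_2\to B_1\otimes A^{\otimes s}\otimes B_2$ for every $s$. Realizing this
simplicial $B_1$-algebra gives $\Psi(B_1\otimes B_2)\simeq\Psi(B_1\otimes_AB_2)$. For
$n<\infty$, the truncation $\Oo_n\otimes_A\Oo_n\to\Oo_n$ is a finite composite of
square-zero extensions. So is its base change $B_1\otimes_AB_2\to B_1\otimes_{\Oo_n}B_2$,
and $\Psi$ inverts it. For $n=\infty$, pass to the colimit. Now take $\pi_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tors}]
There are three steps.

\emph{Step 1: the points.}
Let $\Pp\in Z_p$, so $R_\Pp\otimes T\ne0$. If $\RE R_\Pp\ne0$, the nilpotence theorem
\cite{HS} gives $K(n)\otimes\RE R_\Pp\neq0$ for some $1\le n\le\infty$. Then $\Pp=e_n$, as
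in Lemma~\ref{lem:ring}(b). Otherwise $R_\Pp\otimes W\neq0$ by Lemma~\ref{lem:W}. Now $W$
is the colimit of the bounded objects $\tau_{\ge-k}W$, and a bounded object is a finite
extension of $A$-modules. So $R_\Pp\otimes A\neq0$, and $\Pp$ is in the image of
$\varphi$. By Lemma~\ref{lem:Y}, $\varphi(\supp\Oo_1)$ is the closed set $\supp(Y)$, and
it contains no $e_n$.

\emph{Step 2: injectivity.}
Let $x\neq y$ in $\supp(\Oo_1)$. If they have the same finite height, then
Lemma~\ref{lem:test} with $X=\PP^m_+$ and $m$ large separates $\varphi(x)$ from
$\varphi(y)$.

In the other cases we use Lemma~\ref{lem:steel}. Its hypothesis holds because, for compact
$X$ and large $d$, the object $\Phi\sigma_dX$ lies in $a_\infty=0$. So it suffices to find
rings $R$, $R'$ in $\Tt$ with compact acyclics $\varphi(x)$, $\varphi(y)$ and with
$R\otimes R'=0$.

If $x$ has height $n$ and $y$ has greater height, take $R=R_x\otimes_Av_n^{-1}\Oo_n$ and
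$R'=R_y\otimes_A\Oo_{n+1}$. Lemma~\ref{lem:frob} gives $v_n^{-1}\Oo_n\otimes\Oo_{n+1}=0$,
as required.

Finally let $x$, $y$ correspond to invariant primes $\mathfrak p$, $\mathfrak q$ of
$H^{\ev}(D)$. We may assume there is a homogeneous
$z\in\mathfrak p\smallsetminus\mathfrak q$. Let $B$ be the commutative
$\Oo_\infty$-algebra $\Oo(G/D)$. Its modules form $\Ind D^b(D)$. Let $R$, $R'$ be the
$B$-algebras attached to $\mathfrak p$, $\mathfrak q$ in Lemma~\ref{lem:ring}. We have
\[
\pi_{-*,0}(B\otimes_{\Oo_\infty}B)=H^*(D)\otimes\Oo(G/D),
\]
and the two unit maps from $H^*(D)$ are the inclusion and the coaction. As $\mathfrak p$
is invariant, the right image of $z$ lies in the ideal generated by the left image of
$\mathfrak p$. Apply Lemma~\ref{lem:frob} with $B_1=B\otimes_{\FF_p}\FF_p^{tS^1}$ and
$B_2=B$, using the periodicity class of $\FF_p^{tS^1}$ to move even classes to degree
zero. It shows that a power of $1\otimes z$ lies in the ideal generated by
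$\mathfrak p\otimes1$ in $\pi_{*,0}(B\otimes B)$. Elements of $\mathfrak p$ are nilpotent
in $R$, while $z$ is invertible in $R'$. Hence $R\otimes R'=0$.

\emph{Step 3: the topology.}
We adapt Sanders' argument that faithful functors induce quotient maps \cite{San}. The
bijection $\varphi:\supp(\Oo_1)\to\supp(Y)$ is a homeomorphism for the constructible
topologies. So it suffices to show, for $M\in\Dd$ with support in $\supp(\Oo_1)$, that the
constructible set $Z=\varphi(\supp M)$ is stable under specialization.

Suppose not. Constructible sets are closed under unions and intersections of chains of
primes. By Zorn's lemma there are primes $\Pp\sto\Qq$, with none strictly between them,
such that $\Pp\in Z$ and $\Qq\notin Z$. Choose $X'\in\Pp\smallsetminus\Qq$. The set
$\{\Pp,\Qq\}$ is the filtered intersection of the sets $\supp(X)\cap U(X'')$ with
$X\notin\Pp$ and $X''\in\Qq$. By compactness, $Z$ agrees with $U(X')$ on one of these
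sets. Replace $X$ by $X\otimes Y$, so that it is a finite extension of $A$-modules, and
localize everything away from $X''$.

Let $E\to\one\to E'$ be the triangle of the finite localization away from $X'$. The
support of $\Phi X$ is the disjoint union of those of $\Phi X\otimes_AM$ and
$\Phi(X\otimes X')$. By \cite[Theorem 2.11]{Bal07}, $\Phi X$ splits accordingly. So
$\Phi(X\otimes E')$ is compact and killed by $\Phi E$. Therefore
$\Hom_\Tt(X\otimes E',N\otimes E)=0$ for every $A$-module $N$, and hence also for
$N=\Sigma X$. Thus $X\otimes E'$ is a summand of $X$. It is then compact, with support
containing $\Pp$ but not $\Qq$. This contradicts $\Pp\sto\Qq$.
\end{proof}

From now on we identify $\supp(\Oo_1)$ with its image in $Z_p$.

\section{The rational fiber}\label{sec:rat}

After inverting $2$, the category $\SHA(F)$ splits into a plus part, where $[-1]$ is
nilpotent, and a minus part, where it is invertible. The rational plus part is
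$\mathrm{DM}(F;\Q)$ \cite[\S16.2]{CD}. So the points of $\supp(\one/[-1])$ lying in no
$Z_p$ are the primes of compact rational Tate motives.

\begin{theorem}\label{thm:rat}
Over any field, the only prime of compact rational Tate motives is zero.
\end{theorem}

We call the corresponding point $a_0$. The idea of the proof comes from the theorem of
Voevodsky \cite{Voe} and Voisin \cite{Voi} that algebraically trivial cycles are smash
nilpotent.

\begin{lemma}\label{lem:path}
Let $C$ be a smooth connected affine curve over an algebraically closed field $F$, and let
$c_0,c_1\in C(F)$. Let $B=M(C)^\vee$, and form $P=\one\otimes_B\one$ using $c_0$ and
$c_1$. Then $R\otimes P\neq0$ for every nonzero ring $R$ in $\mathrm{DM}(F;\Q)$.
\end{lemma}
\begin{proof}
Call a dualizable $V$ \emph{even of rank $d$} if it has categorical dimension $d$ and
$\bigwedge^{d+1}V=0$. Even objects are closed under extensions and tensor products, by the
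usual formulas for exterior powers. The object $V=\Sigma(B/\one)$ is an extension of
copies of $\Q(-1)$ by $h^1(\overline C)[1]$, so it is even by \cite{Kim}. The bar
filtration of $P$ has $P_0=\one$ and $P_n/P_{n-1}=V^{\otimes n}$. So each $P_n$ is even of
some rank $d$, and $P_n/P_0$ is even of rank $d-1$.

If $R\otimes P=0$, then $R\to R\otimes P_n$ is null for some $n$. So $P_n\to P_n/P_0$ is
split monic after tensoring with $R$, and so are its tensor powers. Thus
$R\otimes\bigwedge^dP_n$ is a retract of $R\otimes\bigwedge^d(P_n/P_0)=0$. But
$\bigwedge^dP_n$ has dimension $1$, so $\one$ is a retract of its endomorphism object.
Hence $R=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rat}]
Let $X\neq0$ be a compact Tate motive and $R\neq0$ a ring. By Lemma~\ref{lem:ring} it
suffices to show that $R\otimes X\neq0$. Rationally, base change to $\overline F$ is
faithful on compact objects, so assume $F$ algebraically closed. Let $F_0\subseteq F$ be
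the algebraic closure of the prime field. The theorem holds over $F_0$, by Peter
\cite{Pet} for $\overline\Q$ and by Quillen's computation of the $K$-theory of finite
fields otherwise.

Spread $X$ out to a Tate motive over a smooth connected affine $F_0$-variety $U$, so that
$X$ is its fiber at a point of $U(F)$. Let $X_0$ be its fiber at a point of $U(F_0)$,
extended to $F$. Join the two points by a map $C\to U_F$ from a curve as in
Lemma~\ref{lem:path}. Compact Tate motives over $C$ form the thick subcategory of
$B$-modules generated by the $B(n)$, and taking the fiber at $c_i$ is base change along
$c_i:B\to\one$. Hence $P\otimes X\simeq P\otimes X_0$.

Applying Lemma~\ref{lem:path} to the ring $X^\vee\otimes X$ shows that $X_0\ne0$. As $X_0$
comes from $F_0$, it generates the unit ideal. Therefore
$R\otimes P\otimes X\simeq R\otimes P\otimes X_0$ is nonzero, again by
Lemma~\ref{lem:path}.
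\end{proof}

\section{Specializations}\label{sec:spec}

By \cite{Bac18}, inverting $[-1]$ turns $\SHA(F)$ into the category of sheaves of spectra
on $X_F$. This is generated by its unit, so the open set $U(\one/[-1])$ of $\Spc(\Cc(F))$
is $X_F\times\Spc(\SH^{\mathrm{fin}})$, as in \cite[\S5]{HO}. We now have all the points,
and we compute their closures. Recall that $S_p$ is closed.

\subsection{The points $a_n$ and $e_n$}

\begin{prop}\label{prop:ae}
For $n\geq1$, the closure of $a_n$ is $\{a_m\}_{m\ge n}$, and that of $e_n$ is
$\{a_m,e_m\}_{m\ge n}$. The closure of $a_0$ consists of $a_0$ and all $a_{p,m}$ and
$e_{p,m}$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:rat}, $a_0$ is the kernel both of $\RE(-)[1/p]$ and of the fiber at a
formal group over $\Q$. The relations $a_0\sto e_n\sto e_m$ are then classical. The
relations $a_0\sto a_n\sto a_m$ hold because perfect complexes on $\mathcal M$ have closed
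support.

Let $X\in a_n$. Let $\mathbf K$ be the motivic Morava $K$-theory obtained from $\MGL$ by
killing $p$ and the other generators and, if $n<\infty$, inverting $v_n$. Then
$N=\mathbf K\otimes X$ is bounded below and $A\otimes N=0$. So
$N\simeq\tau_{>0}\one\otimes N$ is infinitely connective, and $\MGL\otimes N=0$. As $N$ is
an $\MGL$-module, it is zero. Applying $\RE$ gives $X\in e_n$. Thus $e_n\sto a_n$.

It remains to exclude other specializations. Lemma~\ref{lem:test} with $X=\PP^m_+$ and $m$
large shows that $a_0$ specializes to no $\Pp(\fG,H)$. Hence no $a_n$ or $e_n$ does. The
set $\supp(\Oo_n)$ is closed, which settles the case of $a_n$. Finally we show that
$e_{n+1}\not\sto a_n$ for $1\le n<\infty$, following Kuhn--Lloyd \cite{KL}.

Let $k=p^{n+1}$, and let $\mathbb L$ be the complement of the zero section of $\Oo(-p)$
over $\PP^{k-1}$. At height $n$, the fiber of $\mathbb L_+$ is dual, up to an even shift,
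to the cone of $[p](z)$ on $K[z]/z^k$. Its homology has even and odd dimension $k/p$. The
realization of $\mathbb L$ is a lens space with $k$ even and $k$ odd cells. Its cell
filtration is split by $K(n+1)$, since $[p](z)=0$ modulo $z^k$ at that height. By
Lemma~\ref{lem:smith},
\begin{equation}\label{eq:lens}
\sigma_d(\mathbb L_+)\in a_n\smallsetminus e_{n+1}
\quad\text{for }d=k+\lfloor k/(p-1)\rfloor.\qedhere
\end{equation}
\end{proof}

\subsection{The points $q_h$}

\begin{prop}\label{prop:q}
The closure of $q_h$ is $\{q_m,w_m\}_{m\ge h}\cup\{a_n\}_{n\ge(p-1)h}$.
\end{prop}
\begin{proof}
Clearly $q_h\sto a_{(p-1)h}$. Next, a bounded complex of finite
$K[\![u]\!][\partial]/\partial^p$-modules is perfect if its derived reduction modulo $u$
is. So a formal group over $K[\![u]\!]$, acted on by a group scheme with this group
algebra, gives a specialization from its generic fiber to its special fiber. Deforming a
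formal $\Z_p[\zeta]$-module of relative height $h+1$ to relative height $h$ gives
$q_h\sto q_{h+1}$.

For $q_h\sto w_h$, conjugate $\fG$ and the automorphism \eqref{eq:zeta} by $z\mapsto uz$.
The special fiber becomes additive. Put $v=u^{p^h-1}$. The operator
$\delta=(\zeta^*-1)/v$ is integral and reduces to $cz^{p^h}d/dz$. The subgroup
$\{s\mid s^p=v^{p-1}s\}$ of $\GG_a$ acts by
\[
z\longmapsto\sum_{i<p}\frac{s(s-v)\cdots(s-(i-1)v)}{i!}\,\delta^i(z).
\]
Indeed, after inverting $u$ this is the action of $C_p$, with $s=jv$ acting as $\zeta^j$.
At $u=0$ it is $z\mapsto z+csz^{p^h}$, which gives $w_h$.

Conversely, the closure of $q_h$ lies in $\supp(\Oo_{(p-1)h})$, so we need only consider
$S_p$. Let $X=\PP^{p^h-1}_+$. The group $C_p$ acts trivially on its fiber, and hence on
that of $X^\sharp$. So $X^\sharp\notin q_h$. But $X^\sharp\in w_m$ for $m<h$, by
Lemma~\ref{lem:test}.

Now let $y\in S_p$ be given by $H=\GG_{a(r)}$ with $r\ge2$. Lemma~\ref{lem:test} provides
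a nonzero vector bundle $V$ whose fibers are free over both $C_p$ and $H$. Let $TS^pV$ be
the bundle of symmetric tensors in $V^{\otimes p}$. Over $C_p$ its fiber is a permutation
module with a fixed basis element, so $TS^pV\notin q_h$.

Over $H$ its fiber is a sum of projectives and copies of $B=TS^p\Oo(H)$. This is a local
algebra. Multiplication maps it equivariantly onto the subalgebra $\Oo(H/\GG_{a(1)})$ of
$p$th powers, with nilpotent kernel. So $B$ has a finite filtration by equivariant modules
over $\Oo(H/\GG_{a(1)})$, and lies in the thick ideal this algebra generates. As $r\ge2$,
the algebra is projective over a nontrivial quotient of $H$. Hence $TS^pV\in y$, and
$q_h\not\sto y$.
\end{proof}

\subsection{The real points}
By the plus--minus splitting, a point of type (4) can specialize outside that subspace
only into $Z_2$. It must then be some $r_{\alpha,n}$. So let $p=2$.

\begin{prop}\label{prop:r}
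For $n<\infty$, the closure of $r_{\alpha,n}$ meets $Z_2$ in the closure of
$\{e_{n+1},q_{n+1}\}$. The closure of $r_{\alpha,\infty}$ meets it in
$\{e_\infty,a_\infty\}$.
\end{prop}
\begin{proof}
\emph{Step 1: the upper bound.}
Let $1\le n<\infty$ and $k=2^{n+1}$. The spectrum $K(n)$ splits the cell filtration of
$\R\PP^{k-1}$. The real realization of $\mathbb L$ is two copies of this space. So the
object \eqref{eq:lens} is not in $r_{\alpha,n}$, by Lemma~\ref{lem:smith}. Thus
$r_{\alpha,n}\not\sto a_n$, which excludes $a_m$, $e_m$ and $q_m$ for $m\le n$. Likewise
$(\PP^{k-1}_+)^\sharp$ lies in $w_m$ for $m\le n$, but not in $r_{\alpha,n}$.

Let $y\in S_2$ have $r\ge2$. The quaternionic projective space $X=H\PP^m_+$ is pure, with
cells $S^{4i,2i}$ \cite{PW,RSO}. Its cohomology is generated by a second Chern class, so
its fiber at the additive group is dual to $K[z^2]/z^{2m+2}$. For large $m$ the group
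$\GG_{a(r)}$ acts nontrivially on it, so $X^\sharp\in y$. The real realization of $X$ has
only even cells, so $X^\sharp\notin r_{\alpha,0}$. Hence no $r_{\alpha,n}$ specializes to
$y$. This proves the upper bound for all finite $n$, and so also for $n=\infty$.

\emph{Step 2: reduction to $\R$.}
We must show that an object $X$ of $e_{n+1}$ or $q_{n+1}$ lies in every $r_{\alpha,n}$. We
may take $F$ finitely generated. The set of $\alpha$ with $X\notin r_{\alpha,n}$ is open
and closed. Orderings induced by embeddings into $\R$ are dense, by the Artin--Lang
theorem and the density of generic real points on a smooth model. So we may take $F=\R$.
Then $r_{\alpha,n}\sto e_{n+1}$, for $n\le\infty$, is the inclusion of Balmer--Sanders
\cite{BS}, pulled back along equivariant Betti realization.

\emph{Step 3: the point $q_{n+1}$.}
Let $E$ be Lubin--Tate theory of height $n+1$, with $C_2$ acting by the formal inverse.
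Let $C_2\times C_2'$ act on $E$ through the sum map, where $C_2'$ is a second copy of
$C_2$. Let $\mathcal S$ be right adjoint to Betti realization from $\Tt$ to spectra with
$C_2$-action. Then $\mathbf E=\tau_{\ge0}\mathcal S(E)$ is a commutative algebra with an
action of $C_2'$.

Hahn and Shi \cite{HSh} show that $E$ is Real oriented and that
$\pi_{2w,w}\mathcal S(E)\cong\pi_{2w}E$. So there is a homotopy ring map
$\MGL\to\mathbf E$, and realization identifies $\MGL_{2*,*}\mathbf E$ with the comodule
algebra $MU_{2*}E$. Let $X\in q_{n+1}$ and put $R=X^\vee\otimes X$. By the Adams
resolution, $\Gamma_0(\tau_{\le0}\mathbf E\otimes R)$ is the endomorphism ring of the
pullback of $\Phi X$ to $\Spec E_0$, with $C_2'$ acting by the formal inverse. That
pullback is perfect over $E_0[C_2']$, because its special fiber is perfect over the group
algebra. So this ring has vanishing Tate construction.

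The higher Postnikov layers of $\mathbf E$ give modules over this ring. Hence
$\Gamma_0(\tau_{\le i}\mathbf E\otimes R)^{tC_2'}=0$ for all $i$. Moreover
$\tau_{>i}\mathbf E$ is a retract of $\MGL\otimes\tau_{>i}\mathbf E$, so the connectivity
of $\Gamma_0(\tau_{>i}\mathbf E\otimes R)$ tends to infinity. The Tate construction thus
commutes with the limit over $i$, and $\Gamma_0(\mathbf E\otimes R)^{tC_2'}=0$.

There are ring maps
\[
\Gamma_0(\mathbf E\otimes R)\longrightarrow(E\otimes R(\mathbb C))^{hC_2}
\longrightarrow E\otimes R(\mathbb C).
\]
They are equivariant when $C_2'$ is identified with the diagonal of $C_2\times C_2'$. The
diagonal acts trivially on $E$ and by complex conjugation on $R(\mathbb C)$. As
$R(\mathbb C)$ is a finite $C_2$-spectrum with geometric fixed points $R(\R)$, we conclude
that $E^{tC_2}\otimes R(\R)=0$, for the trivial action on $E$. But $E^{tC_2}$ is not
$K(n)$-acyclic \cite{HSa}. So $K(n)\otimes X(\R)=0$, that is, $X\in r_{\alpha,n}$.
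\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The points are given by Proposition~\ref{prop:D}, Theorems~\ref{thm:tors} and
\ref{thm:rat}, and the description of $U(\one/[-1])$. The specializations are given by
Propositions~\ref{prop:ae}, \ref{prop:q} and \ref{prop:r}.

A closed set missing $a_0$ lies in $\supp(X)$ for some $X\in a_0$. Then $X/[-1]$ is killed
by a positive integer, so the set meets only finitely many $Z_p$. The other conditions are
clearly necessary.

Conversely, let $C$ satisfy the conditions. Then $C\cap Z_p$ is the union of $C\cap S_p$
and the closures of at most three points, so it is closed. Each $Z_p$ is constructible.
Whether $C$ contains $a_0$ or meets only finitely many $Z_p$, it follows that
$C\cap\supp(\one/[-1])$ is constructibly closed. So is $C\cap U(\one/[-1])$. As $C$ is
stable under specialization, it is closed.
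\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fibers}]
The three kinds of primes listed are those containing $[-1]$. Among them only
$([F^\times],2)$ omits $\eta$. The cone of $\eta$ is a shift of $\PP^2$, and it lies in no
$a_n$ or $e_n$. At $p=2$ it lies in $\Pp(\fG,H)$ exactly when $\partial$ acts nontrivially
on the span of $z$ and $z^2$ in $K[z]/z^3$. This happens for $q_1$ and for the points with
$c_{10}\neq0$. In the latter case $x(s)x(t)=0$ forces $\phi x(t)=0$, so the point is
$w_1$.

The ring $\Oo(V_p)$ is countable, so $|S_p|\le2^{\aleph_0}$. Consider the invariant
locally closed locus $x=(t^{1/p}\gamma+t^{1/p^2})b$, where
$\gamma,b\in K\{\!\{\phi\}\!\}$ and $b$ has order exactly $2$. Conjugation by
$g=\sum g_i\phi^i$ replaces $\gamma$ by $(g_0\gamma+g_1\phi)g_0^{-1}$. Rescaling $t$
rescales the coefficients $\gamma_i$. So each condition $\gamma_i=0$ with $i\ge2$ is
invariant and homogeneous. These conditions are independent, which gives $2^{\aleph_0}$
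points.
\end{proof}

\section{Questions}\label{sec:q}

For the cellular category, Theorem~\ref{thm:main} settles the questions of
\cite[\S7]{HO}. Extensions of algebraically closed or real closed fields induce
homeomorphisms. The rational spectrum of an algebraically closed field is a point. The
algebraic and real closures of $F$ together account for all primes. The spectra over
$\mathbb C$ and $\R$ are explicit. Two problems remain.

\begin{question}
What are the fibers of $\Spc(\SHA(F)^c)\to\Spc(\Cc(F))$?
\end{question}

Some are very large \cite{DV}. Showing that the fiber over $a_0$ is a point for
$F=\mathbb C$ would prove the conservativity conjecture, as explained in \cite[\S7]{HO}.
The proof of Theorem~\ref{thm:rat} applies only to Tate motives.

\begin{question}
Can every support in $Z_p$ be realized by taking iterated cones of periodic self-maps and
finite sums?
\end{question}

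\end{document}
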